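# ÉTALE COHOMOLOGY MODULO $\ell$ IN SINGLY EXPONENTIAL TIME

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a probabilistic algorithm that computes, in singly exponential time, the Betti numbers modulo $\ell$ of any quasi-projective scheme in characteristic $p>0$, $p\ne\ell$, and the ranks of the maps induced by a morphism. In fixed ambient dimension its running time is polynomial in $\ell$, $p$ and the size of the equations. Weighted cones reduce the problem to the intersection cohomology of a projective variety. This cohomology is then read off from the zeta functions of random hypersurface sections, reduced modulo $\ell$.

**Contents.** Introduction. I. Reduction to intersection cohomology (§§ 1–3). II. Hypersurface sections (§§ 4–6). III. The algorithm (§§ 7–10). Bibliography.

## Introduction

By [Madore and Orgogozo 2015, théorème 0.1], étale cohomology modulo $\ell$ and its pull-back maps are computable. We prove the following quantitative form of that theorem in positive characteristic.

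**0.1. Theorem.** *Let $q$ be a power of a prime $p$, let $k$ be an algebraic closure of $\mathbb F_q(\tau_1,\dots,\tau_n)$, and let $\ell\neq p$ be a prime. Let $f:Y\to X$ be a morphism between locally closed subschemes of $\mathbb P^n_k$. Suppose that $X$, $Y$ and the graph of $f$ are given by polynomials over $\mathbb F_q$ of total degree at most $d$ in the coordinates and the $\tau_j$. There is a probabilistic algorithm which performs at most*
$$(\ell\,p\,d\log q)^{n^{O(1)}}$$
*bit operations and, with probability at least $2/3$, returns for all $i$ the dimensions of $\mathrm H^i(X,\mathbb F_\ell)$, $\mathrm H^i_c(X,\mathbb F_\ell)$ and $\mathrm H^i(Y,\mathbb F_\ell)$, and the rank of $f^*:\mathrm H^i(X,\mathbb F_\ell)\to \mathrm H^i(Y,\mathbb F_\ell)$.*

Here $n,d\ge2$, logarithms are in base $2$, and the implied constant is absolute. A locally closed set $V(F)\smallsetminus V(F')$ is given by two lists $F,F'$ of (bi)homogeneous polynomials in dense form, each list being linearly independent over $\mathbb F_q$. The rank of $f^*$ gives its matrix in suitable bases, as in [Madore and Orgogozo 2015, 9.1.1]. No smoothness, properness or liftability is assumed, and $\ell=2$ and $p=2$ are allowed.

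**0.2. Earlier work.** The algorithm of Madore and Orgogozo uses unbounded searches. In their ¶ 11.6 they ask for a primitive recursive bound, or even a tower of exponentials. According to [Levrat 2024, § 1], the only general bound known for that algorithm is primitive recursiveness, obtained in Levrat's thesis. Explicit bounds for curves, with more general coefficients, are given in [Jin 2020] and [Levrat 2024]. In characteristic zero one can use topological methods; see [Poonen, Testa and van Luijk 2015].

The idea of finding cohomology in the common factors of the zeta functions of hyperplane sections is Deligne's gcd theorem [Deligne 1980, 4.5.1]. It was applied to torsion in [Gabber 1983]. Effective versions for smooth projective varieties, which compare two random sections using large monodromy modulo $\ell$, appear in [Roy, Saxena and Venkatesh 2025] and [Kweon and Venkatesh 2025]. These are the closest precedents of §§ 5–7. There $\ell$ is an auxiliary prime, chosen so as to avoid torsion, and the output is a factor of the zeta function. Here $\ell$ is imposed and the torsion has to be detected.

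**0.3. Strategy.** Let $W$ be a projective variety of dimension $w$, and consider its sections by hypersurfaces of a degree $m$ *divisible by $\ell$*. Their intersection cohomology modulo $\ell$ has, for large $m$, exactly one non-constant composition factor. Its rank $r(m)$ is a polynomial in $m$, with constant term
$$\chi(W,\mathrm{IC}_W)-\dim \mathrm{IH}^w(W,\mathbb F_\ell)$$
(§ 4). For $w$ even, we show that $r(m)$ is often the degree of the numerator of the quotient of two zeta functions reduced modulo $\ell$ (§§ 5–6). These zeta functions are computed by the algorithm of [Lauder and Wan 2008]. This gives the following result, in which the word "presentation" is defined in **1.4**.

**0.4. Theorem.** *Given a presentation of size $(n,d)$ of a projective variety $W$ over $\mathbb F_q$, the dimensions of all the $\mathrm{IH}^i(W_{\overline{\mathbb F}_q},\mathbb F_\ell)$ can be computed, with probability at least $2/3$, in $(\ell pd\log q)^{n^{O(1)}}$ bit operations.*

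To pass from **0.4** to **0.1** we use a second feature of characteristic $\ell$ coefficients: unipotent local monodromy becomes trivial after extracting a root of $\ell$-power order (§ 2). This takes the place of resolution of singularities and of alterations.

Running through all the random choices and taking the majority answer gives a deterministic statement.

**0.10. Corollary.** *The integers of Theorem **0.1** can be computed deterministically in space $(\ell pd\log q)^{n^{O(1)}}$.*

**0.11. Remarks.** Repetition makes the probability of error as small as desired. The answer is not certified, and no cocycles are produced; see § 10.

A scheme over an explicit finite extension of $\mathbb F_q(\tau_1,\dots,\tau_n)$ can be viewed over the smaller field. This multiplies all dimensions and ranks by the separable degree. Thus the theorem covers every quasi-projective scheme over an algebraically closed field of characteristic $p$.

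Deciding whether $\mathrm H^0(X,\mathbb F_\ell)\neq0$ is NP-hard already for $q=d=2$, so a bound polynomial in $n$ is not to be expected.

**0.12. Conventions.** We put $\Lambda=\mathbb F_\ell$. Cohomology is geometric, with coefficients in $\Lambda$ by default, and functors are derived. Varieties are geometrically integral. Unless a finite field is specified, we work over an arbitrary algebraically closed field $k$ of characteristic $p$. We write $\mathrm{IC}_Y$ for the perverse intersection complex with coefficients in $\Lambda$, and put
$$\mathrm{IH}^i(Y)=\mathrm H^{i-\dim Y}(Y,\mathrm{IC}_Y),\qquad ih^i(Y)=\dim\mathrm{IH}^i(Y).$$
The formalism of [BBD] is used freely.

A quantity is **moderate** if it is at most $(\ell d)^{n^C}$ for an effective absolute constant $C$. This notion is unchanged if $n$ is replaced by a polynomial in $n$ and $d$ by a moderate quantity. We make such replacements only a bounded number of times.

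**0.13. Leitfaden.** Part II depends on Part I only through § 1. Theorem **0.4** is proved in § 7 and Theorem **0.1** in § 9. Section 8 is not needed for equations over a finite field.

# I. Reduction to intersection cohomology

## 1. Characteristic numbers

We measure a complex by its general linear sections. Similar methods are used in [Sawin et al. 2023] and [Pan, Zhang and Zhang 2026].

**1.1.** Let $K$ be a constructible complex on a smooth variety $Z$. Its singular support $SS(K)\subset T^*Z$ is a closed conical set of pure dimension $\dim Z$. Morphisms transversal to it are universally locally acyclic relative to $K$ [Beilinson 2016]. The characteristic cycle $CC(K)$ is an integral cycle supported on $SS(K)$, with the following properties [Saito 2017, 5.9, 5.13, 5.14, 5.18, 7.6, 7.13].

- **(a)** It is additive in $K$. If $K$ is perverse, it is effective with support $SS(K)$. For $Z'\subset Z$ smooth and closed, $CC(\Lambda_{Z'}[\dim Z'])=[T^*_{Z'}Z]$.
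- **(b)** At an isolated characteristic point $x$ of a function $g$, the total dimension (dimension plus Swan conductor) of $\mathrm R\Phi_g(K)_x[-1]$ is the intersection number $(CC(K),dg)_x$.
- **(c)** If $Z$ is projective and $Z'\subset Z$ is smooth, closed and properly transversal to $SS(K)$, then $\chi(Z',K)=(-1)^{\operatorname{codim}Z'}(CC(K),T^*_{Z'}Z)$.

**1.2.** Take $Z=\mathbb P^N$. We always assume that the support of $K$ is not all of $\mathbb P^N$, which can be arranged by increasing $N$. Then $CC(K)$ is the cone over an $(N-1)$-cycle $\mathbb PCC(K)$ of the incidence variety $\mathbb PT^*\mathbb P^N\subset\mathbb P^N\times\check{\mathbb P}^N$.

The conormal varieties of the linear subspaces $\mathbb P^i$, $0\le i<N$, form a basis of $\mathrm{CH}_{N-1}(\mathbb PT^*\mathbb P^N)$. This basis is dual to the monomials $\xi^i\check\xi^{N-1-i}$ in the two hyperplane classes. Let $\mu_i(K)$ be the coordinates of $\mathbb PCC(K)$, and put $\mu(K)=\sum_i\mu_i(K)$.

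A nonzero effective cycle has nonnegative coordinates, not all zero. Its $i$-th coordinate vanishes if its image in $\mathbb P^N$ has dimension less than $i$. So, on perverse sheaves, $\mu$ bounds the length and does not increase on passing to subquotients.

**1.3. Lemma.** *Let $\chi_j$ be the Euler characteristic of $K$ on a general linear subspace of codimension $j$. Then*
$$\mu_i(K)=(-1)^i(\chi_i-2\chi_{i+1}+\chi_{i+2}).$$
*For a general hypersurface $H$ of degree $m$, the difference $\chi(\mathbb P^N,K)-\chi(H,K)$ is the value of the polynomial*
$$\varepsilon_K(m)=\sum_i\mu_i(K)\,\frac{(m-1)^{i+1}+(-1)^i}{m}.$$
*Moreover $\varepsilon_K(0)=\chi(\mathbb P^N,K)$.*

*Proof.* Let $Z'$ be a general linear subspace or a general hypersurface. The group $\mathrm{PGL}_{N+1}$ acts transitively on $\mathbb P^N$ and on the incidence variety, which has dimension $2N-1$. By Kleiman's dimension theorem, $Z'$ is properly transversal to $SS(K)$. In particular, the closures of $CC(K)$ and $T^*_{Z'}\mathbb P^N$ in the projective completion of $T^*\mathbb P^N$ do not meet at infinity. Their intersection number therefore depends only on the class of $\mathbb PCC(K)$. By **1.1**(a) and (c),
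$$\chi(Z',K)=\sum_i(-1)^i\mu_i(K)\,\chi(Z'\cap\mathbb P^i).$$
It remains to insert $\chi(\mathbb P^i)=i+1$ and $\chi(H\cap\mathbb P^i)=i+1+((1-m)^{i+1}-1)/m$. □

**1.4. Definition.** A **chart of size $(n,d)$** is a smooth closed subvariety $U\subset\mathbb A^n$, of given dimension, cut out by at most $n$ polynomials of degree at most $d$.

A **presentation of size $(n,d)$** of a closed subvariety of $\mathbb A^N$ is such a chart together with an immersion $\phi:U\to\mathbb A^N$ whose image is dense in the subvariety and whose components have degree at most $d$.

For a projective variety $W\subset\mathbb P^N$ we require in addition that $\phi$ be a closed immersion, so that $U\simeq W\cap\{X_0\ne0\}$. After removing linearly dependent components of $\phi$, we may and do assume that $N$ is moderate.

By [Katz 2001], a subscheme of $\mathbb A^n$ defined by $s$ equations of degree at most $d$ satisfies
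$$\sum_i\dim\mathrm H^i_c(-,\mathbb Q_\ell)\le 6\cdot2^s(sd+3)^{n+1}.\tag{1}$$

**1.5. Lemma.** *If the projective variety $W$ has a presentation of size $(n,d)$, then $\mu(\mathrm{IC}_W)$ is moderate.*

*Proof.* Since $U$ is affine, the extension by zero of $\Lambda_U[\dim U]$ is perverse, and $\mathrm{IC}_W$ is a quotient of it. Apply **1.3** and (1) to that extension. □

## 2. Weighted cones

**2.1. Unipotent nearby cycles** (cf. [Beilinson 1987]). Let $j:\mathbb G_m\times Z\to\mathbb A^1\times Z$ and $i:\{0\}\times Z\to\mathbb A^1\times Z$ be the inclusions. Let $I$ be the inertia group at $0$, let $I'$ be the kernel of $I\to\mathbb Z_\ell(1)$, and let $\gamma$ generate $\mathbb Z_\ell(1)$. The order of $I'$ is prime to $\ell$. For $K$ on $\mathbb G_m\times Z$, put
$$\psi K=(\mathrm R\Psi K)^{I'}[-1]=\operatorname{colim}_e\, i^*j_*[e]_*[e]^*K[-1],$$
where $e$ runs through the powers of $\ell$ and $[e]$ is $t\mapsto t^e$. As a direct summand of $\mathrm R\Psi[-1]$, the functor $\psi$ is exact on perverse sheaves [Illusie 1994, 4.5]. The endomorphism $\gamma-1$ is nilpotent, and there is a triangle
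$$i^*j_*K\longrightarrow\psi K[1]\xrightarrow{\ \gamma-1\ }\psi K[1]\longrightarrow.\tag{2}$$

Suppose $Z=\mathbb P^N$, and let $L$ be the *geometric generic* linear subspace of some dimension. Up to a universal homeomorphism, $L\to\mathbb P^N$ is a filtered limit of smooth morphisms. By smooth base change and the colimit formula, $\psi$ commutes with restriction to $L$.

**2.2. Lemma.** *Let $U$ be a chart of size $(n,d)$, and let $(t,\phi):U\to\mathbb G_m\times\mathbb A^N$ be an immersion given by polynomials of degree at most $d$. Let $K$ be the intersection complex of the closure of its image. Then $\psi K$ has moderate length.*

*Proof.* Let $K'$ be the extension by zero of $\Lambda_U[\dim U]$ to $\mathbb G_m\times\mathbb P^N$. By exactness of $\psi$, it suffices to bound $\mu(\psi K')$. By **1.3**, it suffices to bound $|\chi(L,\psi K')|$ for $L$ geometric generic of codimension at most $n$.

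Let $F$ be the geometric generic fibre of $t$ on $\phi^{-1}(L)$. By **2.1** and proper base change, $\chi(L,\psi K')$ is, up to sign, the Euler characteristic of $\mathrm H_c^*(F,\Lambda)^{I'}$. Taking $I'$-invariants is exact, so the universal coefficient sequences show that this is also the Euler characteristic of $\mathrm H_c^*(F,\mathbb Q_\ell)^{I'}$. Now apply (1). □

**2.3. Contraction** (cf. [Springer 1984]). Let $\mathbb G_m$ act with positive weights on the fibres of $\pi:B\times\mathbb A^c\to B$, and let $o$ be the zero section. If $K$ is equivariant, then $\pi_*K\simeq o^*K$.

Indeed, we may assume $o^*K=0$. The pull-back of $K$ under the extension of the action to $\mathbb A^1$ is then $j_!\Lambda_{\mathbb G_m}\boxtimes K$. Its direct image on $B$ vanishes by the Künneth formula, and restriction to $1\in\mathbb A^1$ shows that $\pi_*K$ is a retract of that direct image.

**2.4. Proposition.** *Let $B$ be an affine space, let $Y\subset B\times\mathbb A^c$ be a closed subvariety with a presentation of size $(n,d)$, and let $f:Y\to B$ be the projection. For $e$ a power of $\ell$, let $C\subset\mathbb A^1\times B\times\mathbb A^c$ be the closure of*
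$$\{(t,x,t^ey): t\ne0,\ (x,y)\in Y\},$$
*and put $o(x)=(0,x,0)$. As soon as $e$ exceeds a moderate bound, we have for all $a$*
$$ih^a(C)=ih^a(Y),\qquad \dim\mathrm H^a(B,o^!\mathrm{IC}_C)=\dim\mathrm H^{a-1}(B,f_!\mathrm{IC}_Y).$$

*Proof.* Let $K_e$ be the intersection complex of $C\cap\{t\neq0\}\simeq\mathbb G_m\times Y$. Then $K_e=[e]^*K_1$. So $\psi K_e$ is $\psi K_1$ with $\gamma$ replaced by $\gamma^e$. Take $e$ at least the length of $\psi K_1$, which is moderate by **2.2**. Then
$$\gamma^e-1=(\gamma-1)^e=0,$$
and the triangle (2) for $K_e$ splits. Since $i^*j_{!*}K_e={}^p\tau_{\le-1}i^*j_*K_e$, we obtain
$$i^*j_*K_e\simeq i^*\mathrm{IC}_C\oplus i^*\mathrm{IC}_C[-1].$$

Both $j_*K_e$ and $\mathrm{IC}_C$ are equivariant for the action with weight $1$ on $t$ and weight $e$ on $\mathbb A^c$. Put $A=o^*\mathrm{IC}_C$ and $A'=f_*\mathrm{IC}_Y[1]$. Restrict the last isomorphism to the zero section. By **2.3** and the Künneth formula for $\mathbb G_m\times Y$, we get
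$$A\oplus A[-1]\simeq A'\oplus A'[-1].$$

Take Poincaré polynomials of $\mathrm R\Gamma(B,-)$ and cancel the factor $1+T$. Since $\mathrm R\Gamma(B,A)=\mathrm R\Gamma(C,\mathrm{IC}_C)$ by **2.3**, this gives the first equality. For the second, apply Verdier duality on $B$ before taking Poincaré polynomials. The duals of $A$ and $A'$ are $o^!\mathrm{IC}_C$ and $f_!\mathrm{IC}_Y[-1]$. □

## 3. From an affine scheme to a projective variety

For $X$ closed in $\mathbb A^n$, put $\widetilde{\mathrm H}^i(X)=\mathrm H^{i+1}(\mathbb A^n,X)$. This is the reduced cohomology of $X$. It vanishes unless $-1\le i\le n$.

**3.1. Proposition.** *Let $X\subsetneq\mathbb A^n$ be defined by polynomials $f_0,\dots,f_n$ of degree at most $d$. Over their field of definition one can write down a presentation of size $(O(n),\text{moderate})$ of a projective variety $W$ such that*
$$\dim\widetilde{\mathrm H}^i(X)=ih^{i+2n+2}(W)-ih^{i+2n}(W)\qquad(-1\le i\le n).$$

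*Proof. First cone.* Put $B=\mathbb A^n$ and
$$Y=\Big\{(x,y)\in B\times\mathbb A^{n+1}:\sum y_jf_j(x)=1\Big\}.$$
This is an affine bundle of rank $n$ over $B\smallsetminus X$, hence a chart of dimension $2n$. The complex $f_!\mathrm{IC}_Y$ is the extension by zero of $\Lambda_{B\smallsetminus X}$.

Let $C$ be the cone given by **2.4**, with exponent $e$. It has dimension $2n+1$, and
$$\dim\mathrm H^a(B,o^!\mathrm{IC}_C)=\dim\widetilde{\mathrm H}^{a-2}(X).$$
Moreover $\mathrm H^a(C,\mathrm{IC}_C)=0$ for $a\ge0$, by Artin vanishing on $Y$. For $C^\circ=C\smallsetminus o(B)$, the localization sequence therefore gives
$$ih^{i+2n+2}(C^\circ)=\dim\widetilde{\mathrm H}^i(X)\qquad(i\ge-1).\tag{3}$$

*Second cone.* Let
$$Y'=\Big\{(t,x,y;v,v_0,\dots,v_n)\in C\times\mathbb A^{n+2}:vt+\sum v_jy_j=1\Big\}.$$
This affine variety has dimension $a:=3n+2$. It is an affine bundle over $C^\circ$, so it has the same intersection cohomology. Its open subset $Y'_t=\{t\neq0\}$ is smooth, and is defined by the displayed equation and $\sum y_jf_j=t^e$. With the extra coordinate $1/t$ it becomes a chart, which presents $Y'$.

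Apply **2.4** to $Y'$, with a point as base. We get an exponent $e'$ and a cone $C'$, with a new coordinate $t'$, such that $ih^j(C')=ih^j(C^\circ)$ for all $j$. These numbers vanish for $j>a$.

*Projectivization.* Give $t'$ the weight $\ell^a$, the other coordinates of $C'$ the weight $\ell^ae'$, and new variables $z_0,\dots,z_a$ the weight $1$. Put
$$W=\operatorname{Proj}\mathscr O(C')[z_0,\dots,z_a].$$
The locus $z_0=\dots=z_a=0$ has codimension $a+1$. Removing it does not change $\mathrm{IH}^j$ for $j\le a$.

For $b\ge0$, let $W_b\to\mathbb P^a$ be the bundle with fibre $C'$ associated with $\mathscr O(\ell^b)$ and with the action of weights $(1,e')$. The complement of the above locus is $W_a$. The Leray spectral sequence of $W_b$ has
$$E_2=\mathrm H^*(\mathbb P^a)\otimes\mathrm{IH}^*(C'),$$
and its differentials are $\mathrm H^*(\mathbb P^a)$-linear. Now $W_{b+1}$ is the pull-back of $W_b$ under $(z_j)\mapsto(z_j^\ell)$, and this map induces zero on $\mathrm H^{>0}(\mathbb P^a,\Lambda)$. Hence, if $d_2,\dots,d_{b+1}$ vanish for $W_b$, then $d_2,\dots,d_{b+2}$ vanish for $W_{b+1}$: they do so on $E^{0,*}$ by naturality, and then everywhere by linearity. By induction the sequence for $W_a$ degenerates. Thus
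$$ih^j(W)-ih^{j-2}(W)=ih^j(C')\qquad(j\le a).$$
Together with (3), this is the required formula.

*Presentation.* The weights are powers of $\ell$ dividing $\omega=\ell^ae'$. A monomial whose weight is a multiple of $\omega$ is a product of monomials of weight $\omega$, as one sees by listing its factors by decreasing weight. So the monomials of weight $3\omega$ embed $W$ in a projective space.

Take for $X_0$ the product of $t'$, the coordinate of $C'$ corresponding to $t$, and the appropriate positive power of $z_0$. Then
$$W\cap\{X_0\ne0\}\simeq\mathbb G_m\times Y'_t\times\mathbb A^a.$$
With the coordinates $1/t$ and $1/t'$ included, this is a chart defined by four equations. The affine coordinates of the embedding are monomials of moderate degree on it. □

# II. Hypersurface sections

In this part $W\subsetneq\mathbb P^N$ is a projective variety of dimension $w\ge1$, over a finite or an algebraically closed field. We assume that $U=W\cap\{X_0\ne0\}$ is smooth and nonempty. We put $P=\mathrm{IC}_W$, and fix an integer $\mu\ge\mu(P)$ and a positive multiple $m$ of $\ell$.

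## 4. The variable part of the cohomology

**4.1.** Let $V$ be the affine space of forms of degree $m$ on $\mathbb P^N$, and let $H_h$ be the hypersurface defined by $h$. Call $x\in W$ **characteristic** for $h$ if $h(x)=0$ and $dh(x)\in SS(P)$. For $x\in U$, this means that $h|_U$ vanishes to order at least two at $x$.

Let $\Sigma_a$ be the geometric components of $SS(P)$. Since the $1$-jet of $h$ at a point is arbitrary, the pairs $(x,[h])$ with $h(x)=0$ and $dh(x)\in\Sigma_a$ form an irreducible closed set $\widetilde\Delta_a$ of dimension $\dim\mathbb P(V)-1$. Let $\Delta_a$ be its image in $\mathbb P(V)$, and put
$$\Delta=\bigcup_a\Delta_a,\qquad S=\mathbb P(V)\smallsetminus\Delta.$$
A hat will denote the corresponding cone in $V$.

Let $\mathscr R$ be the direct image on $\mathbb P(V)$ of the pull-back of $P[-1]$ to the universal hypersurface. Its stalks are $\mathscr R_h=\mathrm R\Gamma(H_h,P)[-1]$. By **1.1**, the family is universally locally acyclic away from the characteristic points. In particular, the cohomology sheaves of $\mathscr R$ are lisse on $S$.

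**4.2. Proposition.** *The integer*
$$r=r(m)=\varepsilon_P(m)-ih^w(W)$$
*is nonnegative. If $r\ge2$, exactly one composition factor $\mathscr V$ of $\bigoplus_i\mathscr H^i\mathscr R|_S$ is not geometrically constant. It occurs in degree $0$, has rank $r$, is geometrically absolutely irreducible, and satisfies $\mathscr V^\vee\simeq\mathscr V(w-1)$.*

The proof combines the comparison of the Radon and Fourier transforms [Brylinski 1986] with the usual computation of the intersection complex of a cone (cf. [Juteau, Mautner and Williamson 2012]).

*Proof.* Let $Z\subset V^\vee$ be the affine cone over the $m$-th Veronese image of $W$. Then $Z\smallsetminus0$ is the complement of the zero section in the line bundle $\mathscr O_W(-m)$. The Chern class of this bundle vanishes modulo $\ell$, so
$$\dim\mathrm H^i(Z\smallsetminus0,\mathrm{IC}_Z)=\dim\mathrm H^{i+1}(W,P)+\dim\mathrm H^i(W,P).$$
By **2.3**, the stalk $(\mathrm{IC}_Z)_0$ is $\tau_{\le-1}\mathrm R\Gamma(Z\smallsetminus0,\mathrm{IC}_Z)$. Its Euler characteristic telescopes to $-ih^w(W)$.

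Extend the coefficients to $\Lambda'=\Lambda(\mu_p)$. Let $\mathscr L$ be the Artin–Schreier sheaf on $V^\vee\times V$ attached to the pairing and to a nontrivial character of $\mathbb F_p$. Put
$$\mathscr F=\mathrm{pr}_{2!}(\mathrm{pr}_1^*\mathrm{IC}_Z\otimes\mathscr L).$$
The Fourier transform is an exact equivalence on perverse sheaves [Katz and Laumon 1985, § 2]. So $\mathscr F[\dim V]$ is perverse and geometrically absolutely simple.

Define $\mathscr F'$ in the same way from $Z\smallsetminus0$. Integration along the fibres of $\mathscr O_W(-m)$ gives, on $V\smallsetminus0$, the second of the triangles
$$\mathscr F'\to\mathscr F\to(\mathrm{IC}_Z)_0\to,\qquad \mathscr F'\to\mathscr R(-1)\to\mathrm R\Gamma(W,P)[1]\to.\tag{4}$$
Their third terms are geometrically constant. Therefore $\mathscr F|_{\hat S}$ is lisse, and is zero or an irreducible local system in degree $0$. By (4) and **1.3**, its rank is
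$$-\chi(H_h,P)+\chi(W,P)-ih^w(W)=r.$$

Suppose $r\geq 2$. By (4), $\mathscr F(1)|_{\hat S}$ is the only geometrically non-constant factor of the cohomology sheaves of $\mathscr R\otimes\Lambda'$, and it occurs once. Since $\pi_1(\hat S)\to\pi_1(S)$ is surjective, it is $\mathscr V\otimes\Lambda'$ for a unique factor $\mathscr V$ of $\mathscr H^0\mathscr R|_S$. In particular it does not depend on the character. The Fourier transform commutes with duality up to inversion of the character and a twist by $\dim V$. As $\mathbb D\,\mathrm{IC}_Z=\mathrm{IC}_Z(w+1)$, we get $\mathscr F^\vee\simeq\mathscr F(w+1)$ on $\hat S$. This gives the last assertion. □

**4.3. Corollary.** *We have $ih^w(W)\le\mu\ell^w$. The sum of the Betti numbers modulo $\ell$ of a closed subscheme of $\mathbb A^n$ defined in degrees at most $d$ is moderate.*

*Proof.* For $m=\ell$, the inequality $r\ge0$ gives $ih^w(W)\le\varepsilon_P(\ell)\le\mu\ell^w$.

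Presentations of two projective varieties give a presentation of their product, by the Segre embedding. The middle intersection Betti numbers of $W\times\mathbb P^w$ and $W\times\mathbb P^{w+1}$ add up to $\sum_j ih^j(W)$. By **1.5**, this sum is moderate when $W$ has a presentation of size $(n,d)$. Finally, a closed subset of $\mathbb A^n$ is defined by $n+1$ general linear combinations of its equations, so **3.1** applies. □

## 5. Monodromy

**5.1.** In §§ 5–6 the base field is $\mathbb F_Q$, and we assume
$$Q\equiv1\pmod\ell,\qquad w\text{ even},\qquad m-1\ge4\mu(w+\ell).$$
Put $\nu=\mu(w+1)(m-1)^w$. All terms of $\varepsilon_P(m)$ are nonnegative, and $\mu_w(P)=\deg W\ge1$. With **4.3** this gives $r\ge\frac12(m-1)^w-\mu\ell^w$. On the other hand $r\le\varepsilon_P(m)\le\mu(m-1)^w$. Hence
$$r>\mu w(m-1)^{w-1},\qquad 16\le r\le\nu.\tag{5}$$

Let $\Sigma_0$ be the closure of the conormal bundle of $U$. The other $\Sigma_a$ lie over $W\smallsetminus U$. For a representation $M$ of an inertia group $I$ on a curve, write $\operatorname{Art}(M)=\dim M/M^I+\operatorname{Sw}(M)$. This integer does not increase on passing to subquotients.

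**5.2. Lemma.** *The set $\Delta$ is a hypersurface of degree at most $\nu$, and $\Delta_0$ is one of its components. The geometric generic member of $\Delta_0$ has a single characteristic point, which is an ordinary double point of $U\cap H_h$. For a general line $L\subset\mathbb P(V)$,*
$$\sum_{h\in L\cap\Delta}\operatorname{Art}_h(\mathscr V|_L)\le\nu,\qquad\sum_{h\in L\cap(\Delta\smallsetminus\Delta_0)}\operatorname{Art}_h(\mathscr V|_L)<r.$$

*Proof.* Since $m\ge3$, the $1$-jets of $h$ at two distinct points are independent. The triples $(x,y,[h])$ with $x\ne y$ both characteristic thus form a set of dimension at most $\dim\mathbb P(V)-2$. So the $\Delta_a$ are distinct hypersurfaces, and their general members have one characteristic point. The assertion on $\Delta_0$ follows because $2$-jets are arbitrary and a general quadratic form in an even number of variables is nondegenerate, in every characteristic.

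Let $L$ be a general line, spanned by $h_1$ and $h_2$. Its members have no characteristic point on the base locus. They are smooth along $W$, because failure of this condition has codimension at least $N+1-w\ge2$.

For $h\in L\cap\Delta$, the vanishing cycles of $P[-1]$ are perverse [Illusie 1994, 4.6] and supported at one point. They form a vector space $\Phi_h$ in degree $0$. The exact sequence $\mathrm H^0(\mathscr R_h)\to\mathrm H^0(\mathscr R_{\bar\eta})\to\Phi_h$ shows that
$$\operatorname{Art}_h(\mathscr V|_L)\le\dim\Phi_h+\operatorname{Sw}\Phi_h.$$
Let $\Theta\subset\mathbb PT^*\mathbb P^N$ be the closure of the graph of $[d(h_1/h_2)]$. By **1.1**(b), the right-hand sides are exactly the local intersection numbers of $\Theta$ with $\mathbb PCC(P)$. They are positive.

The intersection number of $\Theta$ with the conormal variety of $\mathbb P^i$ is the number of singular points, with multiplicity, in a general pencil of degree $m$ on $\mathbb P^i$. This number is $(i+1)(m-1)^i$. The sum of the local numbers is therefore
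$$\sum_i\mu_i(P)(i+1)(m-1)^i\le\nu.$$
This bounds both $\deg\Delta$ and the first sum. The components $\Sigma_a$ with $a\ne0$ contribute only to the $\mu_i(P)$ with $i<w$. Their total contribution is at most $\mu w(m-1)^{w-1}$, which is less than $r$ by (5). □

**5.3.** We use the following classification [McLaughlin 1967; McLaughlin 1969]. An irreducible subgroup of $\mathrm{SL}_r(\mathbb F_\ell)$ generated by transvections is $\mathrm{SL}_r(\mathbb F_\ell)$ or, for $r$ even, one of the following:

- **(i)** $\mathrm{Sp}_r(\mathbb F_\ell)$;
- **(ii)** for $\ell=2$, an orthogonal group $\mathrm O^\pm_r(\mathbb F_2)$;
- **(iii)** for $\ell=2$, the group $\mathfrak S_{r+1}$ or $\mathfrak S_{r+2}$, acting on the nontrivial composition factor of its permutation module.

**5.4. Proposition.** *The arithmetic and geometric monodromy groups of $\mathscr V$ are equal. This group $G$ is of type* (i), (ii) *or* (iii), *and is generated by the inertia groups at the generic point of $\Delta_0$.*

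*Proof.* Let $G$ be the subgroup generated by these inertia groups. It is contained in the geometric monodromy group and is normal in the arithmetic one.

*Transvections.* At the generic point of $\Delta_0$, the vanishing cycles are those of an ordinary double point in odd dimension $w-1$. They form a line on which inertia acts trivially [SGA 7, XV, §§ 2–3]. So each element of inertia acts on $\mathscr V$ as a transvection or as the identity.

The action is not trivial. Otherwise $\mathscr F[\dim V]$, which is an intermediate extension from $\hat S$, would be lisse at the generic point of $\hat\Delta_0$. By (4), $\mathscr R$ would be lisse there too, and the vanishing cycles would be zero.

*Irreducibility.* Let $c$ be the number of isotypic components of the restriction of $\mathscr V$ to $G$. By Clifford's theorem, $\mathscr V$ is geometrically the direct image of a local system of rank $r/c$ on a connected étale cover of $S$ of degree $c$. This cover is unramified at the generic point of $\Delta_0$.

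By Bertini's theorem [Jouanolou 1983, 6.3], it induces over a general line a connected separable cover $L'\to L$ of smooth projective curves. This cover is unramified outside $L\cap(\Delta\smallsetminus\Delta_0)$. Let $\delta_h$ be the exponent of its discriminant at $h$. The formula for the conductor of an induced representation gives $\operatorname{Art}_h(\mathscr V|_L)\ge(r/c)\delta_h$. The Riemann–Hurwitz formula gives $\sum\delta_h\ge2c-2$. By **5.2**,
$$\frac rc(2c-2)<r,$$
so $c=1$. Since $G$ contains a transvection, the unique isotypic component has multiplicity one. Thus $G$ is irreducible.

*Conclusion.* Since $Q\equiv1\pmod\ell$, Proposition **4.2** shows that the arithmetic group preserves a nondegenerate bilinear form. This excludes $G=\mathrm{SL}_r$. It remains to see that the arithmetic group is no larger than $G$.

In case (i), the invariant bilinear form is a multiple of the symplectic form. In case (ii), $G$ preserves a unique nonzero quadratic form, which its normalizer must also preserve. In case (iii), every automorphism of $G$ is inner and its centralizer in $\mathrm{GL}_r(\mathbb F_2)$ is trivial. □

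**5.5. Lemma.** *Two independent uniformly distributed elements of $G$ have coprime characteristic polynomials with probability at least $1/(8r^2)$.*

*Proof.* In $\mathfrak S_b$, with $b=r+1$ or $r+2$, consider a $b$-cycle and a $(b-1)$-cycle. Their only possible common eigenvalue is $1$. The cycle of odd length $r+1$ has characteristic polynomial $(T^{r+1}-1)/(T-1)$, which does not vanish at $1$. Such a pair occurs with probability at least $1/(b(b-1))$, which is enough.

In cases (i) and (ii), write $r=2s$, with $s\ge8$. The group $G$ contains a cyclic group $A\subset\overline{\mathbb F}_\ell^\times$ in which $t$ acts with eigenvalues $t^{\pm\ell^i}$, $0\le i<s$. For $\mathrm{Sp}$ and $\mathrm O^+$, take $A=\mathbb F_{\ell^s}^\times$ acting on $\mathbb F_{\ell^s}$ and its dual. For $\mathrm O^-$, take the subgroup of order $2^s+1$ of $\mathbb F_{2^{2s}}^\times$.

If two eigenvalues of $t$ coincide, then $t^2=1$, or $t^{\ell^i\pm1}=1$ for some $1\le i\le s/2$. This holds for at most $4\ell^{s/2}\le|A|/2$ elements.

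For any other $t$, the centralizer in $G$ consists of the isometries in $\Lambda[t]$, that is, of $A$. Its conjugacy class therefore has density $1/|A|$. The characteristic polynomials of two such elements are equal or coprime, and each polynomial comes from at most $r$ elements of $A$. We obtain $c\ge|A|/(2r)\ge2$ classes with pairwise coprime polynomials. The probability is at least $c(c-1)/|A|^2\ge1/(8r^2)$. □

## 6. Equidistribution

The space $V$ has very large dimension. We need a form of the Chebotarev theorem whose error term does not involve it.

**6.1. Lemma.** *Let $\Omega\subset\mathbb A^M_{\mathbb F_Q}$ be a dense open set, with $Q\ge4$. Let $\mathscr E$ be a local system of $\Lambda$-vector spaces on $\Omega$ whose arithmetic and geometric monodromy groups are the same group $\Gamma$. Suppose that, for every map $\lambda:s\mapsto a+sb$ over $\overline{\mathbb F}_Q$ whose image meets $\Omega$,*
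$$\sum_{x\in\mathbb P^1\smallsetminus\lambda^{-1}\Omega}(1+\operatorname{Sw}_x\lambda^*\mathscr E)\le\sigma.$$
*Then, for every subset $\Gamma'\subset\Gamma$ stable under conjugation,*
$$Q^{-M}\#\{x\in\Omega(\mathbb F_Q):\mathrm{Frob}_x\in\Gamma'\}\le\frac{|\Gamma'|}{|\Gamma|}+6\sigma|\Gamma|Q^{-1/2}.$$

*Proof.* The cardinality on the left is $|\Gamma|^{-1}\sum_{g\in\Gamma'}\#Y^g(\mathbb F_Q)$, where the $Y^g$ are the twists of the $\Gamma$-torsor trivializing $\mathscr E$. Fix one twist $Y$, and put $\theta(R)=R^{-M}\#Y(\mathbb F_R)$ for $R$ a power of $Q$. Put $A=\sigma|\Gamma|$. It suffices to prove that $\theta(Q)\le1+6AQ^{-1/2}$.

For $(a,b)\in\mathbb F_R^{2M}$, let $Y_\lambda$ be the pull-back of $Y$ to $\mathbb A^1$. It is empty or a smooth affine curve. At each point, the breaks of the regular representation of $\Gamma$ are at most the Swan conductor of $\lambda^*\mathscr E$, because $\mathscr E$ is faithful. The Grothendieck–Ogg–Shafarevich formula therefore gives $\dim\mathrm H^1_c(Y_\lambda,\mathbb Q_\ell)\le A$.

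A geometric component defined over $\mathbb F_R$ is also defined over $\mathbb F_{R^2}$. By the Weil bound,
$$R^{-1}\#Y_\lambda(\mathbb F_R)\le R^{-2}\#Y_\lambda(\mathbb F_{R^2})+2AR^{-1/2}.$$
Average this over $(a,b)$. The point $a+sb$ is uniformly distributed in $\mathbb F_R^M$ if $s\in\mathbb F_R$, and in $\mathbb F_{R^2}^M$ if $s\in\mathbb F_{R^2}\smallsetminus\mathbb F_R$. Hence
$$\theta(R)\le\theta(R^2)+|\Gamma|/R+2AR^{-1/2}\le\theta(R^2)+3AR^{-1/2}.$$
Since $Y$ is geometrically irreducible, $\theta(R)$ tends to $1$ by the Lang–Weil theorem. Summing over $R=Q,Q^2,Q^4,\dots$ gives the result. □

**6.2.** Put $u=X_0^m$, and let $\Omega\subset V$ be the set of $h$ such that $h$ and $h-u$ both lie in $\hat S$. For $h\in V(\mathbb F_Q)$, regard $h/u$ as a function on $U$. Zeta functions are quotients of integer polynomials with constant term $1$, so we may form
$$\zeta_h(T)=\frac{Z(\{x\in U:(h/u)(x)=0\},T)}{Z(\{x\in U:(h/u)(x)=1\},T)}\bmod\ell\quad\in\mathbb F_\ell(T).$$
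Let $D(h)$ be the degree of the numerator of $\zeta_h$ in lowest terms.

**6.3. Proposition.** *Suppose $Q\ge\ell^{6\nu^2}$, and let $h$ be uniformly distributed in $V(\mathbb F_Q)$. Then*
$$\Pr[D(h)>r]\le\frac{2\nu}Q,\qquad\Pr[D(h)=r]\ge\frac1{16\nu^2}.$$

*Proof. The quotient of zeta functions.* Let $h\in\Omega(\mathbb F_Q)$. The hypersurfaces $H_h$ and $H_{h-u}$ have the same intersection with $W\smallsetminus U$. The contribution of this intersection therefore cancels in the quotient of the Frobenius determinants on $\mathscr R_h$ and $\mathscr R_{h-u}$. On $U$ we have $P=\Lambda[w]$, with $w$ even. By the trace formula modulo $\ell$ [SGA 4½, Fonctions $L$ mod $\ell^n$, 2.2], that quotient is $\zeta_h$. The geometrically constant factors of **4.2** also cancel, so
$$\zeta_h(T)=\frac{\det(1-T\,\mathrm{Frob}\mid\mathscr V_h)}{\det(1-T\,\mathrm{Frob}\mid\mathscr V_{h-u})}.$$
Thus $D(h)\le r$, with equality exactly when these two polynomials are coprime. The complement of $\Omega$ is a hypersurface of degree at most $2\nu$. This proves the first inequality.

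*Joint monodromy.* Let $\mathscr E$ be the local system on $\Omega$ with stalks $\mathscr V_h\oplus\mathscr V_{h-u}$. Its geometric monodromy group $\Gamma\subset G\times G$ maps onto both factors. We claim that $\hat\Delta_0\not\subset\hat\Delta+u$.

Otherwise $\hat\Delta_0$ would be a cone with vertex $0$ and also with vertex $u$. It would then be stable under translation by all multiples of $u$. Take a general $h\in\hat\Delta_0$, with characteristic point $x$. The set of pairs $(y,c)$ such that $y$ is characteristic for $h-cu$ would be proper and surjective over $\mathbb A^1$. A component dominating $\mathbb A^1$ would have to contain $(x,0)$. But $(x,0)$ is an isolated point of this set, because $x$ is a nondegenerate critical point of $h/u$ on $U$. This proves the claim.

The inertia group at the generic point of $\hat\Delta_0$ therefore acts trivially on the second summand. Its conjugates generate $G\times1$ by **5.4**. So $\Gamma=G\times G$, and this is also the arithmetic group.

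*Counting.* By **5.2**, the sum $\sum_{h\in L\cap\Delta}(r+\operatorname{Sw}_h\mathscr V|_L)$ is at most $(r+1)\nu$ for a general line $L$. The Deligne–Laumon theorem says that this sum can only decrease under specialization [Laumon 1981, 2.1.1]. So the bound holds for every line not contained in $\Delta$.

A map $s\mapsto a+sb$ to $V$ induces either a constant map to $\mathbb P(V)$ or an isomorphism of $\mathbb P^1$ onto a line. Lemma **6.1** thus applies with
$$\sigma=2\nu+1+2(r+1)\nu\le3\nu^2,\qquad|\Gamma|\le\ell^{2\nu^2}.$$
Take for $\Gamma'$ the set of pairs whose characteristic polynomials are not coprime. By **5.5**, and since $\nu\geq16$,
$$\Pr[D(h)=r]\ge\frac1{8\nu^2}-\frac{2\nu}Q-18\nu^2\ell^{2\nu^2}Q^{-1/2}\ge\frac1{16\nu^2}.\qquad\square$$

# III. The algorithm

## 7. Computation of intersection cohomology

We prove Theorem **0.4**. Let $W$ be given by a presentation $(U,\phi)$ of size $(n,d)$ over $\mathbb F_q$. We may assume $w\ge1$.

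**7.1. Zeta functions.** By [Lauder and Wan 2008, Theorem 1], the zeta function of a hypersurface of degree $D$ in $\mathbb A^n_{\mathbb F_Q}$ can be computed deterministically in $(pD^n\log Q)^{O(n)}$ bit operations. By inclusion–exclusion, the zeta function of a set defined by at most $n+1$ equations is obtained from those of fewer than $2^{n+1}$ hypersurfaces, defined by products of these equations.

**7.2. Computation of $r(m)$.** Suppose that $w$ is even. Take for $\mu$ a moderate bound given by **1.5**, and let $m$ be a moderate multiple of $\ell$ satisfying **5.1**. Then $\nu$ is moderate. Let $Q$ be the least power of $q^{\ell-1}$ that is at least $\ell^{6\nu^2}$. The field $\mathbb F_Q$ has moderate degree over $\mathbb F_q$, and can be constructed in time polynomial in $p$ and $\log Q$.

Draw $16\nu^3$ independent forms $h\in V(\mathbb F_Q)$, and return the largest value of $D(h)$. By **6.3**, the result differs from $r(m)$ with probability at most
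$$\exp(-\nu)+32\nu^4/Q\le2^{-\nu}\le 2^{-\mu}.$$

The forms $h$ are never written down. We need only the polynomial $h(1,\phi_1,\dots,\phi_N)$ in $n$ variables. It is uniformly distributed in the span of the products of at most $m$ of the $\phi_j$. A basis of this span is found by $m$ rounds of multiplication and Gaussian elimination among polynomials of degree at most $md$. These form a space of moderate dimension. Then $D(h)$ is obtained from **7.1** and a gcd in $\mathbb F_\ell[T]$. The total cost is $(\ell pd\log q)^{n^{O(1)}}$.

**7.3. Interpolation.** By **1.3** and **4.2**, $r(m)$ is a polynomial in $m$ of degree at most $w$. From $w+1$ of its values we obtain its constant term. As $w$ is even, this is
$$\delta(W)=I\chi(W)-ih^w(W),\qquad\text{where } I\chi(W)=\sum_j(-1)^jih^j(W).$$

**7.4. Separation of degrees.** Now let $w$ be arbitrary. For $0\le s\le w+2$ with $s\equiv w\pmod2$, apply **7.3** to $W\times\mathbb P^s$. By the Künneth formula, this yields
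$$(s+1)I\chi(W)-\beta_s,\qquad\text{where }\beta_s=\sum_{\substack{j\text{ even}\\|j-w|\le s}}ih^j(W).$$
Since $\beta_w=\beta_{w+2}$, we obtain $I\chi(W)$ and then all the $\beta_s$. By the duality $ih^j=ih^{2w-j}$, we obtain $ih^j(W)$ for every even $j$.

Do the same for $W\times E$, where $E$ is the elliptic curve $y^2+y=x^3$ if $p\ne3$, and $y^2=x^3-x$ if $p=3$. The formula
$$ih^{2j}(W\times E)=ih^{2j}(W)+2\,ih^{2j-1}(W)+ih^{2j-2}(W)$$
gives the odd degrees.

We have called **7.2** only $O(n^2)$ times. After increasing $\mu$ if necessary, the total probability of error is less than $1/3$. This proves Theorem **0.4**. □

## 8. Specialization

**8.1. Lemma.** *Let $\mathscr X\subset\mathbb A^1\times\mathbb A^n$ be closed and defined in degrees at most $d$, and let $\pi:\mathscr X\to\mathbb A^1$ be the projection. Then $\pi_*\Lambda$ is lisse outside a moderate number of points.*

*Proof.* Choose a general $c\in k$. Then $\pi_*\Lambda$ is lisse near $c$, with stalk $\mathrm R\Gamma(\mathscr X_c)$, by generic base change [SGA 4½, Th. finitude, 1.9].

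Let $M$ be a perverse sheaf on $\mathbb A^1$ that is lisse near $c$. The relative cohomology $\mathrm H^*(\mathbb A^1,\{c\};M)$ vanishes in positive degrees by Artin's theorem. It vanishes in degree $-1$ because $\mathscr H^{-1}M$ has no punctual sections. By the Grothendieck–Ogg–Shafarevich formula, its dimension in degree $0$ is $\operatorname{Sw}_\infty M$ plus the sum of the total dimensions of the vanishing cycles of $M$. This is at least the number of points where $M$ is not lisse.

Apply this to the perverse cohomology sheaves of $\pi_*\Lambda$. The number in question is at most $\dim\mathrm H^*(\mathscr X,\mathscr X_c)$, which is moderate by **4.3**. □

**8.2. Proposition.** *With the same notation, for all but a moderate number of $a\in k$, the fibre $\mathscr X_a$ has the same Betti numbers modulo $\ell$ as the geometric generic fibre.*

*Proof.* Let $K$ be the direct image of $\Lambda_{\mathscr X}$ on $\mathbb A^1\times\mathbb P^n$. For $0\le b\le n$, let $L_b\subset\mathbb P^n$ be the geometric generic linear subspace of codimension $b$. As in **2.1**, smooth base change shows that the direct image on $\mathbb A^1$ of $K|_{\mathbb A^1\times L_b}$ is that of the constant sheaf on $\mathscr X\cap(\mathbb A^1\times L_b)$. By **8.1**, all these complexes are lisse at $a$, for all but a moderate number of $a\in k$.

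Fix such an $a$, and let $i$ be the inclusion of $\{a\}\times\mathbb P^n$. Let $\Phi$ be the cone of $i^*K\to(\mathrm R\Psi K)^{I'}$, with nearby cycles taken at $a$. By **2.1** and proper base change, $\mathrm R\Gamma(L_b,\Phi)=0$ for every $b$. If $\Phi$ had a nonempty support of dimension $b$, then $\Phi|_{L_b}$ would be nonzero with finite support, a contradiction. So $\Phi=0$.

The triangle (2) and the localization triangle now give $i^!K\simeq i^*K[-2]$. Since $i^!$ commutes with direct images, $i^*K$ is the direct image of its restriction to $\{a\}\times\mathbb A^n$. That restriction is $\Lambda_{\mathscr X_a}$. Hence $\mathrm R\Gamma(\mathscr X_a)$ is the stalk of $\pi_*\Lambda$ at $a$, a point where this complex is lisse. □

## 9. Structure of the algorithm and a simple example

We prove Theorem **0.1**. Random scalars are drawn from an extension $\mathbb F'$ of $\mathbb F_q$ whose cardinality exceeds a suitable moderate bound.

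**9.1. Number of equations.** Any system of equations of degree at most $d$ in $n$ variables can be replaced by $n+1$ random linear combinations. Indeed, by Bézout's inequality, the zero set of the first $j\le n$ combinations has at most $d^j$ irreducible components. The next combination vanishes on a given component not contained in the original zero set with probability at most $1/|\mathbb F'|$. So the zero set is unchanged, except with probability at most $(n+1)d^n/|\mathbb F'|$.

**9.2. Reduction to closed immersions of affine schemes.** We use the device of [Jouanolou 1973]. The square matrices of size $n+1$ with rank one and trace one form an affine variety. Taking the image makes it an affine bundle over $\mathbb P^n$. A form of positive degree vanishes on the image if and only if it vanishes on every column. Likewise, the complement of $V(g_0,\dots,g_s)$ carries the affine bundle $\sum y_jg_j=1$, and by **9.1** we may take $s=O(n^2)$.

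Apply these constructions to $X\subset\mathbb P^n$ and to the graph of $f$ in $\mathbb P^n\times\mathbb P^n$. We get iterated affine bundles $\widetilde X\to X$ and $\widetilde Y\to Y$. They are closed in affine spaces $\mathbb A^a$ and $\mathbb A^b$ with $a,b=O(n^2)$, and are defined in degrees $O(d)$. The fibre product $Y'=\widetilde X\times_X\widetilde Y$ is defined by the additional quadratic condition that two of the matrices have the same image. By homotopy invariance, the closed immersion
$$Y'\subset X'=\widetilde X\times\mathbb A^b$$
induces $f^*$ on cohomology.

**9.3. Functoriality and supports.** In $\mathbb A^{a+b}\times\mathbb A^1$, with last coordinate $s$, consider the mapping cone
$$M=(X'\times\{0\})\cup(Y'\times\mathbb A^1)\cup(\mathbb A^{a+b}\times\{1\}).$$
Its equations are those of $X'$ multiplied by $s-1$ and those of $Y'$ multiplied by $s(s-1)$. The union of the last two pieces has the cohomology of a point. So $\widetilde{\mathrm H}^i(M)=\mathrm H^i(X',Y')$ by excision. If $\rho_i$ is the rank of $f^*$ in degree $i$, then
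$$\dim\widetilde{\mathrm H}^i(M)=\dim\mathrm H^{i-1}(Y)-\rho_{i-1}+\dim\mathrm H^i(X)-\rho_i.$$
Thus the Betti numbers of the three affine schemes $X'$, $Y'$ and $M$ determine all the $\rho_i$.

If $X=V(F)\smallsetminus V(F')$, then $\mathrm H^*_c(X)$ is the relative cohomology of the pair $(V(F),V(F,F'))$. It is computed in the same way.

**9.4. End of the proof.** We are left with a bounded number of closed subsets of affine spaces of dimension $O(n^2)$, defined in degrees $O(d)$. For each of them we proceed as follows.

1. Replace $\tau_1,\dots,\tau_n$ by random elements of $\mathbb F'$. Apply **8.2** to one parameter at a time, over an algebraic closure of the field of the remaining ones. The Betti numbers are unchanged, except with probability at most a moderate number divided by $|\mathbb F'|$.
2. Reduce the number of equations by **9.1**. If they are all zero, the answer is immediate.
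3. Otherwise write down the presentation of **3.1**, and apply Theorem **0.4**, repeating it enough times to make its error small.

For a suitable $\mathbb F'$, the total probability of error is less than $1/3$. Each step takes $(\ell pd\log q)^{n^{O(1)}}$ bit operations. □

**9.5. Example.** Let $W$ be a smooth projective surface, and let $g$ be the genus of its smooth sections of degree $m$. Proposition **4.2** reads
$$r(m)=2g-2\dim\mathrm H^1(W,\mathbb F_\ell).$$
For an Enriques surface in odd characteristic, the algorithm finds $r=2g$ if $\ell$ is odd and $r=2g-2$ if $\ell=2$. In the second case the canonical class gives a point of order two on the Jacobian of every smooth section. The numerators of their zeta functions therefore share the factor $(1-T)^2$ modulo $2$, although $\mathrm H^1(W,\mathbb Q_2)=0$.

## 10. Questions

The arguments above leave the following problems open.

**10.1.** Make Theorem **0.1** deterministic with the same time bound, or in polynomial space. The main obstacle is to find a form $h$ with $D(h)=r$ without random choices.

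**10.2.** Obtain the same bound for the groups $\mathrm H^i(X,\mathbb Z/\ell^a\mathbb Z)$. Our method also does not answer the question of computing $\ell$-adic Betti numbers in general [Madore and Orgogozo 2015, 11.5].

**10.3.** Replace $p$ by $\log p$ in the bound. A probabilistic algorithm for zeta functions with this dependence, in place of **7.1**, would suffice.

## Bibliography

### Abbreviations

[BBD] A. Beilinson, J. Bernstein and P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

[SGA 4½] P. Deligne, *Cohomologie étale*, Lecture Notes in Math. 569 (1977).

[SGA 7] P. Deligne and N. Katz, *Groupes de monodromie en géométrie algébrique* II, Lecture Notes in Math. 340 (1973).

### References

Beilinson, A. (1987). How to glue perverse sheaves. In *Lecture Notes in Math.* 1289.

Beilinson, A. (2016). Constructible sheaves are holonomic. *Selecta Math.* 22.

Brylinski, J.-L. (1986). Transformations canoniques, dualité projective, théorie de Lefschetz, transformations de Fourier et sommes trigonométriques. *Astérisque* 140–141.

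Deligne, P. (1980). La conjecture de Weil II. *Publ. Math. IHÉS* 52.

Gabber, O. (1983). Sur la torsion dans la cohomologie $\ell$-adique d'une variété. *C. R. Acad. Sci. Paris* 297.

Illusie, L. (1994). Autour du théorème de monodromie locale. *Astérisque* 223.

Jin, J. (2020). Explicit computation of the first étale cohomology on curves. arXiv:1707.08825; published as Computation of étale cohomology on curves in single exponential time, *J. Théor. Nombres Bordeaux* 32.

Jouanolou, J.-P. (1973). Une suite exacte de Mayer–Vietoris en K-théorie algébrique. In *Lecture Notes in Math.* 341.

Jouanolou, J.-P. (1983). *Théorèmes de Bertini et applications*. Birkhäuser.

Juteau, D., C. Mautner and G. Williamson (2012). Perverse sheaves and modular representation theory. *Sémin. Congr.* 24-II.

Katz, N. (2001). Sums of Betti numbers in arbitrary characteristic. *Finite Fields Appl.* 7.

Katz, N. and G. Laumon (1985). Transformation de Fourier et majoration de sommes exponentielles. *Publ. Math. IHÉS* 62.

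Kweon, H. J. and M. Venkatesh (2025). Bornes de torsion et un théorème effectif du pgcd. arXiv:2511.00431.

Lauder, A. and D. Wan (2008). Counting points on varieties over finite fields of small characteristic. In *Algorithmic Number Theory*, MSRI Publ. 44.

Laumon, G. (1981). Semi-continuité du conducteur de Swan (d'après P. Deligne). *Astérisque* 82–83.

Levrat, C. (2024). Computing the cohomology of constructible étale sheaves on curves. *J. Théor. Nombres Bordeaux* 36; arXiv:2306.03283.

Madore, D. and F. Orgogozo (2015). Calculabilité de la cohomologie étale modulo $\ell$. *Algebra Number Theory* 9; numbering as in arXiv:1304.5376.

McLaughlin, J. (1967). Some groups generated by transvections. *Arch. Math.* 18.

McLaughlin, J. (1969). Some subgroups of $\mathrm{SL}_n(\mathbb F_2)$. *Illinois J. Math.* 13.

Pan, X., D. Zhang and X. Zhang (2026). Asymptotic Betti bounds for hypersurfaces in a singular variety. arXiv:2601.20179.

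Poonen, B., D. Testa and R. van Luijk (2015). Computing Néron–Severi groups and cycle class groups. *Compos. Math.* 151.

Roy, D., N. Saxena and M. Venkatesh (2025). Complexity of counting points on curves and the factor $P_1(T)$ of the zeta function of surfaces. arXiv:2511.02262.

Saito, T. (2017). The characteristic cycle and the singular support of a constructible sheaf. *Invent. Math.* 207.

Sawin, W., A. Forey, J. Fresán and E. Kowalski (2023). Quantitative sheaf theory. *J. Amer. Math. Soc.* 36.

Springer, T. A. (1984). A purity result for fixed point varieties in flag manifolds. *J. Fac. Sci. Univ. Tokyo* 31.
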